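\documentclass[oneside,a4paper,leqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title[The index in the Margulis lemma]{An effective index bound in the Margulis lemma on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on an Alexandrov $n$-space with curvature $\ge-1$, the subgroup of $\pi_1(B_1(p))$ generated by small loops at $p$ has a nilpotent subgroup of index $\le n^{Cn}$ and is generated by at most $Cn\log n$ elements, where $C$ is an absolute constant. Earlier bounds on the index came from compactness arguments, even for Riemannian manifolds. Our bounds hold for all discrete isometry groups generated by elements of small displacement. The result is sharp in two respects.

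(1) For discrete isometry groups, the bound $n^{Cn}$ is optimal up to the value of $C$.

(2) The torsion of a nilpotent subgroup of bounded index cannot in general be made central, or even commutative. Thus the torsion conjecture of Kapovitch, Petrunin and Tuschmann does not extend from manifolds to Alexandrov spaces.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the size of the index in the generalized Margulis lemma. Throughout, $n\ge2$. The letters $C$ and $c$ denote positive \emph{absolute} constants, which may change from line to line.

\begin{theorem}[Margulis lemma with an effective index]\label{thm-loops}
There is $\epsilon(n)>0$ with the following property. Let $X$ be a complete Alexandrov $n$-space with curvature $\ge-1$, let $p\in X$, and let $0<\epsilon\le\epsilon(n)$. Then the image of $\pi_1(B_\epsilon(p),p)\to\pi_1(B_1(p),p)$ has a normal nilpotent subgroup of index $\le n^{Cn}$, and it is generated by at most $Cn\log n$ elements.
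\end{theorem}

We deduce this from a theorem on actions that need not be free. Call $(X,p)$ an \emph{admissible $n$-space} if $X$ is a connected length space which is locally an Alexandrov $n$-space with curvature $\ge-1$, and the closed balls $\bar B_r(p)$, $r<1$, are compact. A group of isometries is \emph{discrete} if it acts properly discontinuously; finite stabilizers are allowed. The displacement of an isometry $g$ at $x$ is written $|g|_x=d(x,gx)$.

\begin{theorem}\label{thm-groups}
There is $\epsilon(n)>0$ with the following property. Let $\Gamma$ be a discrete group of isometries of an admissible $n$-space $(X,p)$, generated by elements with $|g|_p\le\epsilon(n)$. Then $\Gamma$ has a normal nilpotent subgroup of index $\le n^{Cn}$, and $\Gamma$ is generated by at most $Cn\log n$ elements.

For no choice of $\epsilon(n)$ can $n^{Cn}$ be replaced by a number less than $2^nn!$.
\end{theorem}

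So the best index bound $w(n)$ in Theorem \ref{thm-groups} satisfies $\log w(n)\asymp n\log n$.

For manifolds with sectional curvature $\ge-1$, Fukaya--Yamaguchi \cite{FY92} found a nilpotent subgroup of finite index. Kapovitch--Petrunin--Tuschmann \cite{KPT10} bounded the index in terms of $n$ for almost nonnegatively curved manifolds, and Kapovitch--Wilking \cite{KW11} did so in the local setting under a lower Ricci bound. The closest earlier work is that of Xu--Yao \cite{XY19}, who proved the index statement of Theorem \ref{thm-loops} with an unspecified constant $w(n)$. Since then, Deng--Santos-Rodr\'iguez--Zamora--Zhao \cite{DSZZ} have obtained a uniform index for the image in $\pi_1(X)$ on $\mathrm{RCD}(K,N)$ spaces; see \cite{CMS} for a local version without control of the index. Breuillard--Green--Tao \cite{BGT12} need only a packing hypothesis, but their subgroup of bounded index is only finite-by-nilpotent.

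The uniform bounds in these papers are proved by contradiction and compactness, and give no rate of growth in $n$. To our knowledge, Theorem \ref{thm-loops} gives the first effective bound, even for closed manifolds of nonnegative sectional curvature. For the number of generators, the bound given by Gromov's short basis \cite{Gr78} is exponential in $n$.

\begin{corollary}\label{cor-nonneg}
Let $X$ be a complete Alexandrov $n$-space with curvature $\ge0$. Then $\pi_1(X)$ has a nilpotent subgroup of index $\le n^{Cn}$ and is generated by at most $Cn\log n$ elements. Moreover, $\dim H_1(X;\F_2)\le Cn$.
\end{corollary}

One may also try to strengthen the word ``nilpotent''. It is conjectured in \cite[Main Conjecture 6.1.2]{KPT10} that for almost nonnegatively curved manifolds the subgroup of bounded index can be chosen with central, or at least commutative, torsion; see \cite{Wi26} for recent partial results. Bru\`e--Naber--Semola \cite{BNS} disproved the analogous statement for Ricci curvature. We show that it also fails on Alexandrov spaces, already in dimension $10$.

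\begin{theorem}\label{thm-torsion}
Let $k\ge3$, let $q$ be an odd prime, and let $\epsilon>0$. There is a compact Alexandrov space $X$ of dimension $(k-1)(2k-1)$, with curvature $\ge-1$ and diameter $<\epsilon$, such that $\pi_1(X)$ is finite and each of its subgroups of index $<q$ maps onto the group of upper unitriangular $k\times k$ matrices over $\F_q$.
\end{theorem}

\begin{remark}\label{rem-limits}
The following are not proved here. We do not determine the exact value of $w(n)$. Our examples of index $2^nn!$ have fixed points; for fundamental groups we only show that the best bound lies between $12^{\lfloor n/3\rfloor}$ and $n^{Cn}$. The constant $\epsilon(n)$ remains ineffective, because we use \cite{BGT12}; this does not affect $C$ or Corollary \ref{cor-nonneg}. Unlike \cite{KW11,DSZZ}, we do not produce a nilpotent basis of length $\le n$. Finally, the spaces in Theorem \ref{thm-torsion} are singular, so they do not decide the conjecture for manifolds.
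\end{remark}

The geometry enters through two estimates for a finite abelian group $A$ of isometries. For subgroups $A'\le A''\le A$ and a coset $w\in A''/A'$, put $|w|_x=\min_{a\in w}|a|_x$. A point is \emph{regular} if its tangent cone is $\R^n$.

\begin{theorem}[Packing at all scales]\label{thm-packing}
Let $A$ be a finite abelian group of isometries of an admissible $n$-space $(X,p)$, and let $x\in B_\rho(p)$ be regular, where $\rho>0$ is the absolute constant of Section \ref{subsec-conv}. Let $A_0\le A_1\le\dots\le A_m\le A$, let $\theta>0$, and let $t_1,\dots,t_m\in(0,\rho]$ satisfy $t_{j+1}\ge2t_j$. Suppose that $E_j\subset A_j/A_{j-1}$ are nonempty sets such that
\[
|w|_x\le t_j\quad(w\in E_j),\qquad |w-w'|_x\ge\theta t_j\quad(w\ne w'\in E_j).
\]
Then $\sum_j\log\#E_j\le C\theta^{-2}n$.
\end{theorem}

\begin{theorem}[A point of almost maximal displacement]\label{thm-point}
Let $A$ be a finite abelian group of isometries of an admissible $n$-space $(X,p)$, and let $0<R\le\rho/4$. There is a regular point $x\in\bar B_R(p)$ such that
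\[
|a|_x\ge(80n)^{-2}\max_{y\in\bar B_R(p)}|a|_y\qquad\text{for all }a\in A.
\]
\end{theorem}

Here is an outline of the argument. Volume comparison bounds a single term in Theorem \ref{thm-packing}; the theorem says that, for fixed $\theta$, all scales together obey a bound of the same order. This replaces the successive blow-ups of \cite{KPT10,XY19}. The maximal displacement on a ball is almost invariant under conjugation, and Theorem \ref{thm-point} compares it with the displacement at one point. This replaces the gradient push. Together the two estimates control the abelian and the semisimple sections of $\Gamma$, with losses that are polynomial in $n$ for each dimension. Finite group theory then gives the index bound.

We use the polynomial Freiman--Ruzsa theorem \cite{GGMT} and the classification of finite simple groups. The latter is to be expected: for finite subgroups of $O(n)$, Theorem \ref{thm-groups} is a nilpotent version of Jordan's theorem with index $n^{Cn}$, and the known bounds of that order in Jordan's theorem rest on the classification \cite{Co07}.

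Theorems \ref{thm-packing} and \ref{thm-point} are proved in Sections 2 and 3. Section 4 reduces the main results to three claims, which are proved in Sections 5 and 6. The Appendix contains the lower bounds and the proof of Theorem \ref{thm-torsion}.

\section{Packing at all scales}

\subsection{Conventions}\label{subsec-conv}
We write $|xy|=d(x,y)$. By the local form of the globalization theorem (see \cite{BGP92} and \cite[Section 3.1]{XY19}), there is an absolute $\rho\in(0,\frac1{100})$ such that, in every admissible space, points of $B_{20\rho}(p)$ are joined by minimal geodesics, and Toponogov comparison and relative volume comparison hold in that ball. Almost every point is regular \cite{OS94}. Geodesics do not branch, and consequently an isometry that fixes a nonempty open set pointwise is the identity.

A \emph{section} of a discrete group $\Gamma$ is a group $A/B$ with $B\vartriangleleft A\le\Gamma$. The quotient $X/B$, pointed at the image of $p$, is again an admissible $n$-space, and $A/B$ acts on it discretely. This action is faithful. Indeed, if $a$ acts trivially, then a small ball in $X$ is covered by the fixed sets of finitely many elements of $Ba$, and one of these sets has interior.

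An element of $A/B$ is \emph{$r$-short} if it has a representative $g\in\Gamma$ with $|g|_p\le r$. Equivalently, it moves the base point of $X/B$ by at most $r$.

\subsection{Proof of Theorem \ref{thm-packing}}
We combine the angle estimate behind Gromov's short basis \cite{Gr78} with Sudakov's inequality \cite[Theorem 3.18]{LT91}. The latter states that if the points of a finite set $U\subset\R^n$ are at mutual distance $\ge\alpha$, and $\xi$ is a standard Gaussian vector, then
\[
\mathbb E\max_{u\in U}\langle\xi,u\rangle\ge c\,\alpha\sqrt{\log\#U}.
\]

\begin{proof}[Proof of Theorem \ref{thm-packing}]
Write $|\cdot|$ for $|\cdot|_x$. Represent each $w\in E_j$ by an element $a\in A_j$ with $|a|=|w|$. Let $v_a\in T_xX=\R^n$ be a vector of length $|a|$ tangent to a minimal geodesic from $x$ to $ax$. Let $U_j$ be the set of the resulting vectors $v_a/t_j$; it lies in the unit ball. Hinge comparison gives $d(ax,a'x)\le2|v_a-v_{a'}|$. Hence $U_j$ consists of $\#E_j$ points at mutual distance $\ge\theta/2$.

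Let $a,b$ be the representatives of elements of $E_i,E_j$, where $i<j$. Since $a\in A_{j-1}$, we have $d(ax,bx)=|b-a|\ge|b|$. If $v_a,v_b$ are nonzero and make an angle $\varphi$, hinge comparison gives
\[
\cosh|b|\le\cosh|a|\cosh|b|-\sinh|a|\sinh|b|\cos\varphi .
\]
Thus $\cos\varphi\le\tanh(|a|/2)/\tanh|b|\le|a|/|b|$, and $\langle v_a,v_b\rangle\le|a|^2$. It follows that
\begin{equation}\label{eq-obtuse}
\langle u,u'\rangle\le2^{-|i-j|}\qquad\text{for all }i,j\text{ and }u\in U_i,\ u'\in U_j.
\end{equation}

For $\xi\in\R^n$, choose $u_j\in U_j$ maximizing $\langle\xi,u_j\rangle$, and put $y_j=\max\{0,\langle\xi,u_j\rangle\}$. As $y_j\ge0$, \eqref{eq-obtuse} gives $|\sum y_ju_j|^2\le3\sum y_j^2$. Therefore
\[
\sum y_j^2=\Big\langle\xi,\sum y_ju_j\Big\rangle\le|\xi|\Big(3\sum y_j^2\Big)^{1/2},
\]
that is, $\sum y_j^2\le3|\xi|^2$. For Gaussian $\xi$ we conclude that
\[
c\,\theta^2\sum_j\log\#E_j\le\sum_j(\mathbb Ey_j)^2\le\mathbb E\sum_jy_j^2\le3n.\qedhere
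\]
\end{proof}

\subsection{Two consequences}
In this subsection $A$ and $x$ are as in Theorem \ref{thm-packing}, and $|\cdot|=|\cdot|_x$.

\begin{proposition}\label{prop-growth}
Let $A_0\le\dots\le A_m\le A$, and let $\tau_j>0$ satisfy $\tau_{j+1}\ge2\tau_j$. Suppose that $|w|>\tau_j$ for all nonzero $w\in W_j=A_j/A_{j-1}$. Then for every $L\ge2$,
\[
\prod_j\#\big\{w\in W_j:|w|\le\min\{L\tau_j,\rho/2\}\big\}\le L^{Cn}.
\]
\end{proposition}

\begin{proof}
Let $\beta_j(s)$ be the number of $w\in W_j$ with $|w|\le\min\{s,\rho/2\}$. Then $\beta_j(\tau_j)=1$. Fix $i\ge0$ and put $s_j=2^i\tau_j$. If $s_j\ge\rho/2$, then $\beta_j(2s_j)=\beta_j(s_j)$. For the other $j$, let $E_j$ be a maximal subset of $\{w\in W_j:|w|\le2s_j\}$ with mutual distances $>s_j$. Then $\beta_j(2s_j)\le\#E_j\cdot\beta_j(s_j)$. Theorem \ref{thm-packing}, with $t_j=2s_j$ and $\theta=\frac12$, yields
\[
\prod_j\beta_j(2^{i+1}\tau_j)\le e^{Cn}\prod_j\beta_j(2^i\tau_j).
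\]
Apply this for $0\le i<\lceil\log_2L\rceil$.
\end{proof}

The second consequence uses the theorem of Gowers--Green--Manners--Tao \cite{GGMT}: a nonempty set $B\subset\F_2^r$ with $\#(B+B)\le K\cdot\#B$ is covered by at most $2K^{12}$ cosets of a subgroup $H$ with $\#H\le\#B$.

\begin{proposition}\label{prop-rank}
If $A\cong\F_2^r$ and $0<|a|\le\rho/4$ for all $a\ne0$, then $r\le Cn$.
\end{proposition}

\begin{proof}
Fix an integer $\nu$ with $(48/49)^\nu\le\frac18$. Starting from $A_0=0$ and $A_0'=A$, we construct subgroups $A_{i-1}<A_i\le A_i'\le A_{i-1}'$ until $A_i=A_i'$.

Suppose that $W=A_{i-1}'/A_{i-1}\ne0$. For $j\in\Z$ put $B_j=\{w\in W:|w|\le2^j\}$ and $f(j)=\log_2\#B_j$. Let $j=j_i$ be the least integer such that
\[
f(j)>0\quad\text{and}\quad f(j+1)\le\tfrac{49}{48}f(j),
\]
and put $f=f(j)\ge1$. Minimality gives $f(j-\nu)\le f/8$. It also gives $B_{j-1}\ne W$, so that $2^{j+1}<\rho$.

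We claim that there are a subgroup $H\le W$ and a set $E_i\subset H\cap B_{j+1}$, with mutual distances $>2^{j-\nu}$, such that
\[
\dim H\le f,\qquad\#E_i\ge2^{f/4}.
\]
If $f<4$, then $B_{j-\nu}=\{0\}$, and we take $H=E_i=\{0,w\}$ with $0\ne w\in B_j$. If $f\ge4$, apply the theorem above to $B_j$, with $K=2^{f/48}$. Some coset of the resulting $H$ contains at least $2^{3f/4-1}$ points of $B_j$. Subtracting one of these points from all of them, we get $\#(H\cap B_{j+1})\ge2^{3f/4-1}$. A maximal subset of $H\cap B_{j+1}$ with mutual distances $>2^{j-\nu}$ then has at least $2^{3f/4-1-f/8}\ge2^{f/4}$ points. This proves the claim.

Given a set of nonzero vectors over $\F_2$, some linear functional is nonzero on at least half of them. Hence $W/H$ has a subspace of codimension $\le f+1$ that meets the image of $B_j$ only in $0$. Let $A_i$ and $A_i'$ be the preimages in $A_{i-1}'$ of $H$ and of this subspace. All nonzero elements of $A_i'/A_i$ have norm $>2^{j_i}$, so $j_{i+1}>j_i$. Moreover,
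\[
1\le\dim(A_{i-1}'/A_{i-1})-\dim(A_i'/A_i)\le2f+1\le12\log_2\#E_i.
\]
Sum over $i$, and apply Theorem \ref{thm-packing} with $t_i=2^{j_i+1}$ and $\theta=2^{-\nu-1}$.
\end{proof}

\section{Displacement functions}

\subsection{Proof of Theorem \ref{thm-point}}
The following inequality is an elementary counterpart of the Lipschitz estimate for gradient flows used in \cite{KPT10}.

\begin{lemma}\label{lem-displacement}
Let $h$ be an isometry with $|h|_p\le\rho$. Let $z,y\in B_\rho(p)$ satisfy $0<\ell=|zy|\le d(z,h^{\pm1}y)$. If $x$ lies on a minimal geodesic $[zy]$, then
\[
|h|_x\ge\frac{\sinh|zx|}{\sinh\ell}\,|h|_y.
\]
\end{lemma}

\begin{proof}
Put $\alpha=\sinh|xy|/\sinh\ell$ and $\beta=\sinh|zx|/\sinh\ell$. Then $\alpha^2+\beta^2+2\alpha\beta\cosh\ell=1$. Toponogov comparison says that
\[
\cosh|wx|\ge\alpha\cosh|wz|+\beta\cosh|wy|\qquad(w\in B_{5\rho}(p)),
\]
and likewise for $hx\in h[zy]$. Use the first inequality with $w=hx$, and then the second with $w=z$ and $w=y$:
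\begin{align*}
\cosh|h|_x&\ge\alpha^2\cosh|h|_z+\beta^2\cosh|h|_y+\alpha\beta\big(\cosh d(z,hy)+\cosh d(y,hz)\big)\\
&\ge1+\beta^2(\cosh|h|_y-1).
\end{align*}
Since $\beta\le1$, this gives $\sinh(|h|_x/2)\ge\beta\sinh(|h|_y/2)\ge\sinh(\beta|h|_y/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-point}]
Let $B=\bar B_R(p)$, let $\mu$ be the normalized volume on $B$, and let $\lambda=\frac1{40n}$. For $y\in B$ put
\[
G_y=\{x\in B:|a|_x\ge\tfrac\lambda2|a|_y\text{ for all }a\in A\}.
\]
We first show that $\mu(G_y)\ge\frac34$. Elements with $|a|_p>\rho$ impose no condition, because their displacements on $B$ differ by a factor of at most $3$.

For $y'$ in the orbit $Ay$, let $D(y')$ be the set of $z\in B$ with $|zy'|=d(z,Ay)$. Let $D'(y')$ be the set of points $x$ that lie on a minimal geodesic $[zy']$, with $z\in D(y')$ and $|zx|=\lambda|zy'|$. These sets are compact. Since $d(z,Ay)\le2R$, we have $D'(y')\subset\bar B_{(1+2\lambda)R}(p)$. As $A$ is abelian, $|a|_{y'}=|a|_y$. So Lemma \ref{lem-displacement} shows that $D'(y')\cap B\subset G_y$.

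The sets $D'(y')$ are pairwise disjoint. Indeed, let $x$ be as above. If $z=y'$, then $x=y'$. Otherwise $z\ne x$, and a second point of $Ay$ nearest to $x$ would make $[zy']$ branch at $x$. In both cases $y'$ is the only point of $Ay$ nearest to $x$.

By Toponogov comparison, $x\mapsto z$ is a well-defined $(1-2\lambda)^{-1}$-Lipschitz map of $D'(y')$ onto $D(y')$. Hence the union of the sets $D'(y')$ has volume at least $(1-2\lambda)^n\vol B$. Volume comparison gives $\vol\bar B_{(1+2\lambda)R}(p)\le(1+4\lambda)^n\vol B$. Therefore
\[
\mu(G_y)\ge(1-2\lambda)^n-\big((1+4\lambda)^n-1\big)\ge\tfrac34.
\]

By Fubini's theorem there is a regular point $x$ with $\mu\{y:x\in G_y\}>\frac12$. Given $a\in A$, let $y_a\in B$ maximize its displacement. Since $\mu(G_{y_a})\ge\frac34$, there is $y\in G_{y_a}$ with $x\in G_y$. Then $|a|_x\ge(\lambda/2)^2|a|_{y_a}$.
\end{proof}

\subsection{Conjugation by short elements}
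Put $\|h\|_R=\max_{\bar B_R(p)}|h|_x$. Clearly $\|h^{-1}\|_R=\|h\|_R$, $\|gh\|_R\le\|g\|_R+\|h\|_R$, and $|h|_p\le\|h\|_R\le|h|_p+2R$.

\begin{lemma}\label{lem-conj}
If $|g|_p\le\delta\le R\le\rho/4$ and $|h|_p\le\rho$, then
\[
\|g^{-1}hg\|_R\le(1+2\delta/R)\,\|h\|_R.
\]
\end{lemma}

\begin{proof}
As $|g^{-1}hg|_x=|h|_{gx}$, the left side is at most $\|h\|_{R+\delta}$. Among the points of $\bar B_{R+\delta}(p)$ at which this maximum is attained, let $y$ be nearest to $p$. We may assume that $|py|>R$. The displacement function of $h$ is $h$-invariant, so $d(p,h^{\pm1}y)\ge|py|$. Lemma \ref{lem-displacement}, with $z=p$ and $|px|=R$, gives
\[
|h|_y\le\frac{\sinh(R+\delta)}{\sinh R}\|h\|_R\le(1+2\delta/R)\|h\|_R.\qedhere
\]
\end{proof}

\section{Margulis lemma with an effective index}

\subsection{Proofs of Theorem \ref{thm-loops} and Corollary \ref{cor-nonneg}}
We first derive these from Theorem \ref{thm-groups}.

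\begin{proof}[Proof of Theorem \ref{thm-loops}]
The universal cover of $B_1(p)$, with its length metric and a base point over $p$, is an admissible $n$-space. A loop in $B_\epsilon(p)$ is homotopic to a product of loops at $p$ of length $\le3\epsilon$. So the group in question is generated by $3\epsilon$-short deck transformations, and Theorem \ref{thm-groups} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-nonneg}]
By the short basis argument, $\pi_1(X)$ is finitely generated. After scaling down the metric, Theorem \ref{thm-groups} applies to its action on the universal cover. In the same way, Proposition \ref{prop-rank} applies to the free action of $H_1(X;\F_2)$ on the corresponding finite cover.
\end{proof}

\subsection{Proof of Theorem \ref{thm-groups}}
A group $N$ \emph{acts nilpotently} on a group $V$ if it acts trivially on all factors of some finite invariant normal series of $V$. The next two sections establish the following.

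\begin{claim}\label{claim}
There is $\delta=\delta(n)\in(0,\rho)$ such that the following hold for the sections of any discrete group of isometries of an admissible $n$-space.
\begin{enumerate}
\item[(A)] If a section $E$ is a direct product of $k$ finite nonabelian simple groups, and all its elements are $\delta$-short, then $k\le Cn$ and $\#E\le n^{Cn}$.
\item[(B)] Let $Q$ be a finite solvable section and $V$ an abelian normal subgroup of $Q$. If both are generated by $\delta$-short elements, then $Q$ has a normal subgroup of index $\le n^{Cn}$ that acts nilpotently on $V$.
\item[(C)] If a section isomorphic to $\F_q^r$, with $q$ prime, is generated by $\delta$-short elements, then $r\le Cn\log n$.
\end{enumerate}
\end{claim}

We also need the main theorem of \cite{BGT12}. Let $P$ be a finite symmetric subset of a group, with $1\in P$, and suppose that $P^2\subset ZP$ for a symmetric set $Z\subset P^3$ with $\#Z\le K$. Then there are a subgroup $\Gamma_1$ and a finite subgroup $H_1\vartriangleleft\Gamma_1$ such that $H_1\subset P^4$, the quotient $\Gamma_1/H_1$ is nilpotent of step $\le I$, and $P$ is covered by $I$ left cosets of $\Gamma_1$. Here $I$ depends only on $K$.

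For a finite group $G$, we write $F(G)$ for its largest nilpotent normal subgroup and $\Phi(G)$ for its Frattini subgroup.

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm-groups}]
Let $S=\{g\in\Gamma:|g|_p\le\epsilon\}$, where $\epsilon=\epsilon(n)$ is chosen below. This is a finite symmetric generating set.

\smallskip
\textbf{Step 1. Choice of $\epsilon$.}
Let $P=\{g\in\Gamma:|g|_p\le\delta/4\}$. Take a maximal set $Z\subset P^2$ for which the points $zp$ are more than $\delta/4$ apart. Then $P^2\subset ZP$, and volume comparison bounds $\#Z$ in terms of $n$. Using $Z\cup Z^{-1}$, we obtain $\Gamma_1$, $H_1$ and $I=I(n)$ as above. Put
\[
J=I!\,n^{C_0n},\qquad\epsilon=\frac{\delta}{4J}.
\]
Here $C_0$ is an absolute integer exceeding the constants that arise in Steps 2 and 3; those depend only on the constants in Claim \ref{claim}.

The number of left cosets of $\Gamma_1$ met by $S^i$ increases strictly until all cosets are met. Since $S^I\subset P$, we get $[\Gamma:\Gamma_1]\le I$, as in \cite{BGT12}. Let $\Gamma_0$ be the normal core of $\Gamma_1$, and let $H$ be the $(I+1)$-st term of its lower central series. Then $H\le H_1$. Thus $H$ and $\Gamma_0$ are normal in $\Gamma$, $[\Gamma:\Gamma_0]\le I!$, the group $\Gamma_0/H$ is nilpotent, and $H$ is a finite group of $\delta$-short elements.

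If a subgroup has index $\le J$ in $\Gamma$, then each of its cosets meets $S^{J-1}$. By Schreier's lemma, it is generated by elements of $S^{2J-1}$. All these elements are $\delta$-short.

In Steps 2 and 3, $G$ is an arbitrary finite quotient of $\Gamma$, and $Q$ is its largest solvable normal subgroup.

\smallskip
\textbf{Step 2. $[G:Q]\le n^{Cn}$.}
Let $\bar\Gamma_0$ and $\bar H$ be the images of $\Gamma_0$ and $H$ in $\bar G=G/Q$. The socle $E$ of $\bar G$ is a product of nonabelian simple groups $S_1,\dots,S_k$, and $\bar G$ embeds in $\Aut E$.

The normal subgroup $E_1=E\cap\bar\Gamma_0$ is a product of some of the $S_i$. Being perfect, it lies in $\bar H$, so its elements are $\delta$-short. The product of the other factors is isomorphic to the section $E\bar\Gamma_0/\bar\Gamma_0$, whose elements are $\delta$-short by Step 1. Claim (A), applied to these two sections, gives $k\le Cn$ and $\#E\le n^{Cn}$. Every finite simple group is generated by two elements \cite{AG84}, so $\#\Aut S_i\le(\#S_i)^2$. Hence
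\[
\#\bar G\le k!\,(\#E)^2\le n^{Cn}.
\]

\smallskip
\textbf{Step 3. $[G:F(G)]\le n^{Cn}$.}
Let $Q_1\le Q_2$ be the intersections of $Q$ with the images of $H$ and $\Gamma_0$ in $G$. Consider the solvable groups
\[
L_1=Q_1,\qquad L_2=Q_2/Q_1,\qquad L_3=Q/Q_2.
\]
By Step 2, $[G:Q_2]\le J$. So $Q$ and $Q_2$ are generated by $\delta$-short elements, and all elements of $L_1$ and $L_3$ are $\delta$-short. Since $L_2$ is nilpotent, each $F_i=F(L_i)$ is generated by $\delta$-short elements.

The group $F_i/[F_i,F_i]$ is an abelian normal subgroup of a quotient of $Q$. Applying Claim (B) three times and intersecting, we find $N\vartriangleleft Q$, of index $\le n^{Cn}$, that acts nilpotently on all three. The lower central factors of $F_i$ are quotients of tensor powers of $F_i/[F_i,F_i]$. Thus $N$ acts nilpotently on $F_i$.

Intersect $N$ with the series $1\le Q_1\le Q_2\le Q$. The factors of the resulting series of $N$ are normal subgroups $N_i\vartriangleleft L_i$. By Gasch\"utz's theorem \cite[Theorem 1.12]{MW93}, $F_i/\Phi(L_i)$ is a faithful completely reducible $L_i/F_i$-module. The normal subgroup $N_i$ acts on it nilpotently, hence trivially. So $N_i\le F_i$, and $N$ acts nilpotently on each $N_i$. Therefore $N$ is nilpotent, and $N\le F(Q)=F(G)$.

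\smallskip
\textbf{Step 4. Return to $\Gamma$.}
The centralizer of $H$ in $\Gamma_0$ is a finitely generated nilpotent subgroup of finite index. So $\Gamma$ is virtually polycyclic. For a normal subgroup $K\vartriangleleft\Gamma$ of finite index, let $N_K$ be the preimage of $F(\Gamma/K)$. Its index is at most $n^{Cn}$, and $N_{K'}\le N_K$ whenever $K'\le K$.

Choose $K$ so that $N=N_K$ has the largest index. Then $N=N_{K'}$ for all such $K'\le K$. Every finite index subgroup of $N$ contains one of these $K'$, so all finite quotients of $N$ are nilpotent. In particular $N$ is polycyclic. By Hirsch's theorem \cite[5.4.18]{Ro96}, a polycyclic group whose finite quotients are all nilpotent is nilpotent. This proves the index bound.

Finally, $N$ is generated by $\delta$-short elements, since its index is at most $J$. A finitely generated nilpotent group needs as many generators as its abelianization. For $N$ this number is the maximum over primes $q$ of $\dim_{\F_q}N/[N,N]N^q$, which is at most $Cn\log n$ by Claim (C). The group $\Gamma/N$ is generated by at most $\log_2[\Gamma:N]\le Cn\log n$ elements.
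\end{proof}

\section{Proof of Claim (A)}

We use two consequences of the classification. Let $S$ be a finite nonabelian simple group.
\begin{enumerate}
\item[(i)] Every element of $S$ is a product of at most $C\log\#S$ conjugates of any given nontrivial element (Liebeck--Shalev \cite[Theorem 1.1]{LS01}).
\item[(ii)] If $S$ is not alternating, it has an abelian subgroup of order $\ge(\#S)^c$.
\end{enumerate}
For (ii), finitely many groups may be ignored. A group of Lie type of rank $l$ over $\F_q$ has order at most $q^{Cl^2}$. It contains an abelian subgroup of order at least $q^{cl^2}$. For bounded $l$, take the center of a root subgroup. For a classical group of large rank, take the block matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$, with blocks of nearly equal size, in a Levi subgroup of type $SL_m$, $m\ge l/2$.

\begin{proof}[Proof of (A)]
Let $R=\rho/12$ and assume $\delta\le R$. Replace $X$ by the quotient on which $E=S_1\times\dots\times S_k$ acts, and write $\|\cdot\|=\|\cdot\|_R$. By Lemma \ref{lem-conj},
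\begin{equation}\label{eq-three}
\|h\|\le\rho/4,\qquad\|g^{-1}hg\|\le3\|h\|\qquad(g,h\in E).
\end{equation}

Apply Proposition \ref{prop-rank} at the point given by Theorem \ref{thm-point}. It shows that every elementary abelian $2$-subgroup of $E$ has rank $\le Cn$. Each $S_i$ has even order, so $k\le Cn$. The alternating group of degree $m\ge5$ contains an elementary abelian $2$-group of rank $2\lfloor m/4\rfloor\ge m/4$. Hence the degrees of the alternating factors have sum $\le Cn$, and the product of these factors has order $\le n^{Cn}$. We may therefore assume that no $S_i$ is alternating, and that $E\ne1$.

Let $\mu_i>0$ be the least norm of a nontrivial element of $S_i$. By (i) and \eqref{eq-three},
\begin{equation}\label{eq-upper}
\|s\|\le C\mu_i\log\#E\qquad(s\in S_i).
\end{equation}
If $g\in E$ has a nontrivial component in $S_i$, then $1\ne g^{-1}s^{-1}gs\in S_i$ for some $s\in S_i$. By \eqref{eq-three}, such an element $g$ satisfies
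\begin{equation}\label{eq-lower}
\|g\|\ge\mu_i/4.
\end{equation}

Choose abelian subgroups $D_i\le S_i$ as in (ii). Let $A=\prod D_i$, and let $x$ be given by Theorem \ref{thm-point} for $A$. Put $A_j=\prod_{\mu_i\le2^j}D_i$, where $j$ runs over a finite interval of integers so large that the chain goes from $1$ to $A$. Put $\tau_j=2^{j-3}(80n)^{-2}$.

By \eqref{eq-lower}, $|a|_x>\tau_j$ for $a\in A_j\setminus A_{j-1}$. By \eqref{eq-upper} and the bound on $k$, every $a\in A_j$ satisfies $|a|_x\le L\tau_j$, where $L=Cn^3\log\#E$. Also $|a|_x\le\rho/4$. Proposition \ref{prop-growth} now gives
\[
(\#E)^c\le\#A=\prod_j\#(A_j/A_{j-1})\le(Cn^3\log\#E)^{Cn}.
\]
Thus $y=\log\#E$ satisfies $y\le Cn\log(ny)$, and so $y\le Cn\log n$.
\end{proof}

\section{Proofs of Claims (B) and (C)}

An abelian section may be arbitrarily large. The next lemma shows that, apart from a subgroup of controlled order, its symmetries come from a lattice of rank $O(n)$. The use of a maximal dissociated set in its proof is a standard device of additive combinatorics.

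\begin{lemma}\label{lem-lattice}
For every $a\ge1$ there is an integer $b\ge1$, independent of $n$, with the following property. Let a finite group $Q$ act by automorphisms on a finite abelian group $W$, preserving a generating set $\Omega$. Suppose that for $1\le L\le n^b$ at most $(nL)^{an}$ elements of $W$ have word length $\le L$. Then
\begin{enumerate}
\item $W$ is generated by at most $bn\log n$ elements;
\item there is a $Q$-invariant subgroup $T\le W$ such that both $T$ and the image of $Q$ in $\Aut(W/T)$ have order $\le n^{bn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $W\ne0$. Constants $C_a$ depend only on $a$, and $b$ is taken large in terms of them. A subset of $\Omega$ is \emph{dissociated} if its subset sums are distinct. If such a set has $r\le n^b$ elements, then $2^r\le(nr)^{an}$, so $r\le C_an\log n$. Subsets of dissociated sets are dissociated. So, for large $b$, this bound holds for all dissociated sets.

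Let $\{\omega_1,\dots,\omega_r\}$ be a maximal one. Every $\omega\in\Omega$ is then a combination of the $\omega_i$ with coefficients $0,\pm1$. This proves (1).

Let $\pi:\Z^\Omega\to W$ send the basis vector $e_\omega$ to $\omega$, and let $\Z^r\subset\Z^\Omega$ be spanned by the $e_{\omega_i}$. The combinations just found define a linear retraction $\sigma:\Z^\Omega\to\Z^r$ with $\pi\sigma=\pi$ and $\|\sigma u\|_1\le r\|u\|_1$. Put
\[
\mathcal R=\{u\in\ker\pi:\|u\|_1\le nr\},\qquad U=\Z^\Omega\cap\operatorname{span}_\R\mathcal R,\qquad T=\pi(U).
\]
These are $Q$-invariant. The group $\Lambda=\Z^\Omega/U$ is free abelian, of rank $d$ say, and maps equivariantly onto $W/T$.

We have $e_\omega-\sigma e_\omega\in\mathcal R$, because $r+1\le nr$. So some $d$ of the $e_{\omega_i}$ are linearly independent modulo $U$. Their $n^d$ combinations with coefficients in $\{0,\dots,n-1\}$ have distinct images in $W$, since otherwise a difference of two would lie in $\mathcal R$. Thus $n^d\le(n^2r)^{an}$, and $d\le C_an$. By Minkowski's theorem, a finite subgroup of $GL_d(\Z)$ has order at most $(2d)!$; see \cite[Chapter IX]{Ne72}. This bounds the image of $Q$ in $\Aut\Lambda$, and hence in $\Aut(W/T)$, by $n^{C_an}$.

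It remains to bound $T$. Choose from $\sigma\mathcal R$ a basis of its real span. This basis consists of at most $r$ vectors of $\ker\pi$, each of norm $\le nr^2$. For $u\in U$, expand $\sigma u$ in this basis and subtract the integer parts of the coefficients. The result is an integer vector of norm $\le nr^3$ with the same image in $W$ as $u$. So all elements of $T$ have word length $\le nr^3$, and $\#T\le(n^2r^3)^{an}\le n^{C_an}$.
\end{proof}

\begin{proof}[Proof of (B) and (C)]
Let $Q$ and $V$ be as in (B). For (C), take both to be the given section. Replace $X$ by the quotient on which $Q$ acts. Let $R=R(n)\le\rho/32$ be a radius to be fixed below, and put $\|\cdot\|=\|\cdot\|_R$ and $\kappa=(80n)^2$. By Theorem \ref{thm-point}, there is a regular point $x$ with
\begin{equation}\label{eq-compare}
\kappa^{-1}\|v\|\le|v|_x\le\|v\|\qquad(v\in V).
\end{equation}
By \eqref{eq-compare} and Theorem \ref{thm-packing} for a single scale, there is an integer $M=M(n)$ with the following property.
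\begin{enumerate}
\item[$(*)$] If $0<8s\le\rho$, a subset of $V$ with norms $\le8s$ and mutual $\|\cdot\|$-distances $>s$ has at most $M$ elements.
\end{enumerate}
Choose $\delta\le R$ so that $\eta=2\delta/R$ satisfies $(1+\eta)^M\le2$. This also meets the requirement on $\delta$ in the proof of (A). By Lemma \ref{lem-conj}, conjugation by a $\delta$-short element multiplies any norm $\le\rho$ by at most $1+\eta$.

\smallskip
\textbf{Step 1. An invariant filtration.}
Let $V(t)$ be generated by the elements of $V$ of norm $\le t$. Then $V(3R)=V$. Put $s_j=2^jR$ for $j_0\le j\le2$, where $j_0$ is so negative that $V(2s_{j_0})=0$.

For $t\in[s_j,2s_j]$, the group $V(t)$ takes at most $M$ values. To see this, choose a new generator at each increase. These generators, together with $0$, have norms $\le2s_j$ and are distinct modulo $V(s_j)$, so $(*)$ applies. Hence two consecutive radii among $(1+\eta)^is_j$, $0\le i\le M$, give the same group $V_j$. This group is normalized by the $\delta$-short elements, and so by $Q$. It satisfies
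\[
V(s_j)\le V_j\le V(2s_j),\qquad V_{j_0}=0,\qquad V_2=V.
\]

Give $W_j=V_j/V_{j-1}$ the quotient norm induced by $\|\cdot\|$. Its nonzero elements have norm $>s_{j-1}$. By $(*)$, its closed ball of radius $4s_j=8s_{j-1}$ has at most $M$ elements. The same pigeonhole argument therefore gives a $Q$-invariant closed ball $\Omega_j\subset W_j$ with radius in $[2s_j,4s_j]$. This ball generates $W_j$.

\smallskip
\textbf{Step 2. Growth.}
Let $W=\bigoplus W_j$, with the invariant generating set $\Omega=\bigcup\Omega_j$. Put $\tau_j=s_j/(2\kappa)$. By \eqref{eq-compare}, $|w|_x>\tau_j$ for nonzero $w\in W_j$. If an element of $W$ has word length $\le L$, its components satisfy $|w_j|_x\le4Ls_j=8\kappa L\tau_j$. Provided that $16LR\le\rho/2$, Proposition \ref{prop-growth} bounds the number of such elements by
\[
(8\kappa L)^{Cn}\le(nL)^{an}.
\]
Here $a$ is an absolute constant; in particular it does not depend on $R$. Let $b$ be the corresponding constant of Lemma \ref{lem-lattice}, and now fix $R=\rho/(32n^b)$. Then that lemma applies to $W$.

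\smallskip
\textbf{Step 3. Conclusion.}
If $V\cong\F_q^r$, then $W\cong\F_q^r$, and (C) follows from Lemma \ref{lem-lattice}(1).

For (B), let $T$ be given by Lemma \ref{lem-lattice}(2), and let $T_1,\dots,T_l$ be its composition factors as a $Q$-module. The P\'alfy--Wolf theorem \cite[Theorem 3.5]{MW93} states that a solvable group acting faithfully and irreducibly on a finite vector space $T_i$ has order at most $(\#T_i)^{9/4}$. Hence the kernel of the action of $Q$ on $W/T\oplus\bigoplus_iT_i$ has index at most
\[
n^{bn}(\#T)^{9/4}\le n^{4bn}.
\]
This kernel acts nilpotently on $W$, hence on each $W_j$, and hence on $V$.
\end{proof}

\section{Appendix on examples}

\subsection{Lower bounds for the index}
Let $\Gamma$ be the group of isometries of $\R^n$ generated by the translations $\epsilon\Z^n$ and the $2^nn!$ signed permutation matrices. It is generated by elements that move the origin by at most $\epsilon$. A nilpotent subgroup $N$ of finite index contains a lattice of translations. Taking iterated commutators with these, we see that the linear part of each element of $N$ is unipotent. Having finite order, it is trivial. So $[\Gamma:N]\ge2^nn!$, which proves the last assertion of Theorem \ref{thm-groups}.

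For fundamental groups, take a product of $\lfloor n/3\rfloor$ Poincar\'e homology spheres and a flat torus, scaled to small diameter. The binary icosahedral group has order $120$, and its nilpotent subgroups have order at most $10$. A nilpotent subgroup of a product lies in the product of its projections. So its index is at least $12^{\lfloor n/3\rfloor}$, as stated in Remark \ref{rem-limits}.

\subsection{Proof of Theorem \ref{thm-torsion}}
The examples are quotients of the standard almost flat nilmanifolds \cite{Gr78} by an involution.

\begin{proof}[Proof of Theorem \ref{thm-torsion}]
Let $U_m$ denote the group of upper unitriangular $m\times m$ matrices, let $e_{ij}$ be the matrix units, and put $m=2k-1$. Let $\sigma$ be conjugation by $\operatorname{diag}(1,-1,1,\dots,1)$, and put
\[
\Lambda=\{g\in U_m(\Z):\sigma(g)\equiv g\pmod q\},\qquad\Delta=\Lambda\rtimes\langle\sigma\rangle.
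\]
Thus $\Lambda$ is the lattice of matrices whose $(i,j)$ entries with $j-i$ odd are divisible by $q$.

For $0<t\le1$, let $g_t$ be the left-invariant metric on $U_m(\R)$ in which the $e_{ij}$, $i<j$, are orthogonal and have length $t^{j-i}$. These metrics are mutually isometric, through conjugation by diagonal matrices. After multiplying them all by one constant, we may assume that their sectional curvatures lie in $[-1,1]$. The group $\Delta$ acts discretely, cocompactly and isometrically for every $g_t$. So $X=\Delta\backslash U_m(\R)$ is a compact Alexandrov space with curvature $\ge-1$, of dimension $m(m-1)/2=(k-1)(2k-1)$. Since $g_t\le t^2g_1$, its diameter is $<\epsilon$ for small $t$.

By Armstrong's theorem \cite{Ar68}, $\pi_1(X)=\Delta/\Delta_0$, where $\Delta_0$ is the normal subgroup generated by the elements that have a fixed point. It contains $\sigma$, and hence $\lambda\,\sigma(\lambda)^{-1}$ for each $\lambda\in\Lambda$. Taking $\lambda=1+qe_{i,i+1}$, we get $1+2qe_{i,i+1}\in\Delta_0$. Their commutators give $1+(2q)^{j-i}e_{ij}\in\Delta_0$ for all $i<j$. These matrices generate a subgroup of finite index in $U_m(\Z)$. Thus $\pi_1(X)$ is finite.

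By the definition of $\Lambda$, the map $\lambda\sigma^e\mapsto\lambda\bmod q$ is a homomorphism $\Delta\to U_m(\F_q)$. Its image consists of the matrices whose entries vanish for $j-i$ odd. Keeping the rows and columns of odd index, we obtain a surjective homomorphism $\phi:\Delta\to U_k(\F_q)$.

An element of $\Delta$ with a fixed point has finite order. This order is at most $2$, because $\Lambda$ is torsion-free of index $2$. As $U_k(\F_q)$ has odd order, $\phi$ factors through $\pi_1(X)$. Finally, a $q$-group has no proper subgroup of index $<q$. So every subgroup of index $<q$ in $\pi_1(X)$ maps onto $U_k(\F_q)$.
\end{proof}

\end{document}
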